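\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dr}{{\rm dr}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}

\title[The Six-Vertex Model at Non-Zero Slope]{Gaussian Free Field Fluctuations of the Six-Vertex Model at Non-Zero Slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the height function of the Six-Vertex (6V) model on a cylinder, with its row averages removed, converges to a Gaussian free field at non-zero slope. The result holds for all weights in the disordered regime $|\Delta|<1$ and for every density $\rho\neq 1/2$ of vertical arrows. The variance is given by the square of the dressed charge, as predicted by Luttinger liquid theory for the XXZ chain in a magnetic field. The proof uses single lines of the lattice as probes. Sliding a line by the Yang--Baxter equation gives a conservation law, and marking a line turns the one-point function into a determinant. We then show that the Bethe vectors computed in this way exhaust an exact sum rule. No completeness of the Bethe ansatz and no FKG inequality are used.
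\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The 6V model on a cylinder}
A configuration of the 6V model on $(\Z/L\Z)\times\Z$ is a family of osculating paths with up and right steps. A vertex has weight $a$ if none or all four of its edges are occupied, $b$ if a single path goes straight through it, and $c$ if a single path turns there. We work in the \emph{disordered regime}
\[
\Delta=\frac{a^2+b^2-c^2}{2ab}=-\cos\gamma,\qquad 0<\gamma<\pi .
\]
A reflection exchanges $a$ and $b$. We may thus assume $a\geq b$ and write
\[
a=\sin(\gamma/2+w),\quad b=\sin(\gamma/2-w),\quad c=\sin\gamma,\qquad 0\leq w<\gamma/2 .
\]

Every row has the same number $N$ of occupied vertical edges. We let $L\to\infty$ with $N/L\to\rho$. The value $\rho=1/2$ is the case of \emph{zero slope}. Reversing all arrows changes $\rho$ into $1-\rho$, so we take $0<\rho<1/2$ throughout.

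Let $T(\eta,\eta')$ be the total weight of a row of vertices with occupied sets $\eta$ below and $\eta'$ above, where $|\eta|=|\eta'|=N$. The matrix $T$ and its transpose have the same positive unit eigenvector $\psi$, with eigenvalue $\Lambda_0$ (see Section~\ref{sec:slide}). The rows of the cylinder form the stationary Markov chain with law $\psi^2$ and kernel
\[
P(\eta,\eta')=\frac{T(\eta,\eta')\,\psi(\eta')}{\Lambda_0\,\psi(\eta)} .
\]
This is the limit of the Boltzmann measures on longer and longer tori, at fixed $L$ and $N$.

Write $n_x(t)\in\{0,1\}$ for the occupation of the $x$-th vertical edge in row $t$. The \emph{centered height function} is defined by
\[
h(x,t)-h(x-1,t)=n_x(t)-N/L,\qquad \sum_x h(x,t)=0 .
\]
It is the usual height function with its mean slope and its row averages removed. For $f$ smooth on $\R/\Z$ and $t\in\R$ we set
\[
h_L(f,t)=\frac1L\sum_x f(x/L)\,h(x,\lfloor tL\rfloor).
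\]

\subsection{The free field conjecture: generalities}
Since the work of Haldane \cite{Hal} and of Bogoliubov, Izergin and Korepin \cite{BIK}, the height function has been expected to converge to a Gaussian free field (GFF) at every density. In the language of the XXZ chain, this is the Luttinger liquid conjecture in a magnetic field.

At $\Delta=0$ the model is a dimer model, for which such limits go back to Kenyon \cite{Ken}. Giuliani, Mastropietro and Toninelli \cite{GMT} treated tilted interacting dimers, and with them the 6V model for \emph{small} $\Delta$. Beyond perturbation theory, the GFF limits that we know of are all at zero slope. After the logarithmic bounds of \cite{DKMO}, convergence in the plane was proved for $-1\leq\Delta\leq-1/2$ by Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM}, and for $a=b$ and $-1\le\Delta<1$ in \cite{OAI}. See \cite{ADHLM} for conformal invariance. At non-zero slope, the Bethe roots and the form factors of individual low-lying states are well understood \cite{Koz,KKMST}. What has been missing is a proof that \emph{no other states contribute}. This is the main purpose of this paper.

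To state the result, let $p$ and $\theta$ be the odd functions with
\[
p'(\lambda)=\frac{2\sin\gamma}{\cosh2\lambda-\cos\gamma},\qquad
\theta'(\lambda)=\frac{2\sin2\gamma}{\cosh2\lambda-\cos2\gamma}.
\]
Given $q>0$, the \emph{dressing} $\chi^\dr$ of a function $\chi$ is the solution of
\begin{equation}\label{eq:dress}
\chi^\dr(\lambda)+\frac1{2\pi}\int_{-q}^q\theta'(\lambda-\nu)\chi^\dr(\nu)\,d\nu=\chi(\lambda),\qquad\lambda\in\R .
\end{equation}
Put $\varrho=(p')^\dr/2\pi$ and $\cZ=1^\dr$, and fix $q$ by the condition $\int_{-q}^q\varrho=\rho$. Finally set
\begin{equation}\label{eq:Ktau}
K=\cZ(q)^2,\qquad \tau=\frac{\chi_w^\dr(q)}{2\pi\varrho(q)},\qquad
\chi_w(\lambda)=\coth(\lambda+\ii w)-\coth(\lambda+\ii w-\ii\gamma).
\end{equation}
For $w=0$, $\tau$ is defined as the limit $w\downarrow0$.

\begin{thm}\label{thm:main}
Let $|\Delta|<1$ and $N/L\to\rho\in(0,1/2)$. Then $K>0$ and $\Rea\tau>0$. Any finite family of the variables $h_L(f,t)$ converges, in law and with all moments, to the corresponding family of a centered Gaussian field $\Gamma$, stationary in $t$, with covariance
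\begin{equation}\label{eq:cov}
\E[\Gamma(f,t)\Gamma(g,0)]=-\frac{K}{2\pi^2}\iint f(x)g(y)\log\big|1-e^{-2\pi(\tau t+\ii(x-y))}\big|\,dx\,dy,\qquad t\geq0 .
\end{equation}
\end{thm}

Thus $\Gamma$ is $\sqrt{K/\pi}$ times the GFF of the cylinder with complex coordinate $\tau t+\ii x$, with its row averages removed. Here the Green function is normalized as $-\frac1{2\pi}\log|z|$. The limitations of the statement are listed in Section~\ref{sec:conclusion}.

Part of our method resembles a device of Debin, Di Francesco and Guitter \cite{DDFG}. To compute arctic curves, they give one line of the lattice its own parameter and move lines across the lattice by the Yang--Baxter equation. A one-point function then becomes a computable 6V partition function, from which macroscopic information is extracted. We use two similar moves to study fluctuations. Sliding a line shows that the \emph{energy current} is conserved, which gives a sum rule with no contribution from high energies. Marking a line expresses the one-point function between two Bethe vectors through a 6V partition function, namely Slavnov's determinant. These algebraic identities are classical. The new point is that the two computations match exactly, which leaves no room for any other state.

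\subsection{Plan of the paper}
Section~\ref{sec:bethe} recalls the correspondence with the XXZ chain and constructs the low-lying Bethe vectors (Theorem~\ref{thm:spec}). Their one-point functions are computed in Section~\ref{sec:ff} (Theorem~\ref{thm:ff}). Section~\ref{sec:gap} bounds the spectral gap from below (Theorem~\ref{thm:gap}). Section~\ref{sec:sum}, the core of the paper, shows that the Bethe vectors exhaust the sum rule (Theorem~\ref{thm:sat}). The Gaussian limit is derived in Section~\ref{sec:gauss}, first on one row and then on the cylinder. Section~\ref{sec:conclusion} contains a few comments. Appendix~\ref{app:dress} deals with dressed functions and Appendix~\ref{app:T} with the eigenvalues of $T$.

Constants $C,c_0>0$ may change from line to line. They may depend on $\gamma,w,\rho$ and on any fixed Fourier mode, excitation or polynomial under discussion, but never on $L$.

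\section{The 6V/XXZ correspondence: Bethe vectors}\label{sec:bethe}

\subsection{Sliding a line}\label{sec:slide}
Give a horizontal line the spectral parameter $u$, that is, the weights
\[
a(u)=-\ii\sinh(\ii\gamma/2-u),\qquad b(u)=-\ii\sinh(\ii\gamma/2+u),\qquad c=\sin\gamma .
\]
Give also an extra factor $e^{\ii\phi}$ to one of its edges when that edge is occupied. We call the resulting transfer matrix $T_\phi(u)$, so that $T=T_0(-\ii w)$. We use the following standard facts \cite{Bax,KBI,Lus}.

By the Yang--Baxter equation, two such lines slide across each other: the matrices $T_\phi(u)$ commute at fixed $\phi$. At $u=-\ii\gamma/2$ the matrix is a multiple of the unit translation composed with $e^{\ii\phi n_x}$, for a single site $x$. For $\phi=0$, its first two logarithmic derivatives at this point are, up to constants,
\begin{equation}\label{eq:HQ}
\begin{aligned}
H&=\sum_x e_x,& e_x&=-\tfrac12\big(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}+\Delta\,\sigma^3_x\sigma^3_{x+1}\big),\\
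Q&=\sum_x j_x,& j_x&=\ii[e_{x-1},e_x],
\end{aligned}
\end{equation}
where $\sigma^3_x=2n_x-1$. For $\phi\neq0$ they are the same operators with a twisted boundary condition. In particular $[H,Q]=0$. Since $\ii[H,e_x]=j_x-j_{x+1}$, this says that the total energy current is conserved.

The transpose of $T_0(u)$ is $T_0(-u)$, and $T_0(u)$ is self-adjoint for real $u$. By the Perron--Frobenius theorem, $H$ has a unique ground state with $N$ particles, which is positive. It is therefore the Perron vector $\psi$ of both $T$ and its transpose. We call $E_N$ its energy, and we write $\cH=H-E_N$ and $\langle O\rangle=\langle\psi,O\psi\rangle$.

For a vector $\lambda=(\lambda_1,\dots,\lambda_N)$ of distinct reals, let $|\lambda\rangle$ be the vector of the algebraic Bethe ansatz, and let
\[
\xi_\lambda(u)=Lp(u)-\sum_{j}\theta(u-\lambda_j).
\]
Suppose that the Bethe equations
\begin{equation}\label{eq:BE}
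\xi_\lambda(\lambda_j)=2\pi I_j+\phi,\qquad j=1,\dots,N,
\end{equation}
hold with $I_j\in\Z+\frac{N+1}2$. Then $|\lambda\rangle$ is an eigenvector of $T_\phi(u)$ with eigenvalue
\begin{equation}\label{eq:Teig}
a(u)^L\Big(1+(-1)^Ne^{\ii\phi-\ii\xi_\lambda(u)}\Big)\prod_j\frac{\sinh(\ii\gamma+u-\lambda_j)}{\sinh(\lambda_j-u)} .
\end{equation}
For $\phi=0$ its momentum is $2\pi\sum_jI_j/L$. With $\varepsilon=-\sin\gamma\,p'$, the eigenvalues of the twisted operators $H$ and $Q$ are
\begin{equation}\label{eq:HQeig}
-\frac{\Delta L}2+\sum_j\varepsilon(\lambda_j)\qquad\text{and}\qquad\pm\sin\gamma\sum_j\varepsilon'(\lambda_j).
\end{equation}
The sign will play no role.

We also need Slavnov's formula \cite{Sla,KMT}. Let $\lambda$ solve \eqref{eq:BE} with $\phi=0$, and let $\nu$ be any vector of $N$ distinct reals. Choose any $I'_k\in\Z+\frac{N+1}2$ and put $\delta_k=\xi_\lambda(\nu_k)-2\pi I'_k$. Then
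\begin{equation}\label{eq:slavnov}
|\langle\lambda|\nu\rangle|=W(\lambda)W(\nu)\prod_{j,k}|\sinh(\lambda_j-\nu_k+\ii\gamma)|\;|\det M| ,
\end{equation}
where $W$ is a smooth positive function and
\begin{equation}\label{eq:M}
\begin{aligned}
M_{jk}&=2\sin(\delta_k/2)\,s(\nu_k-\lambda_j)+\cos(\delta_k/2)\,\theta'(\nu_k-\lambda_j),\\
s(x)&=\coth x-\Rea\coth(x+\ii\gamma)=1/x+O(x).
\end{aligned}
\end{equation}
Up to a factor per column, $M_{jk}$ is the derivative of \eqref{eq:Teig} in $\lambda_j$ at $u=\nu_k$, which is the usual form of the formula. For $\nu=\lambda$, $M$ becomes the Gaudin matrix
\[
G(\lambda)_{jk}=\xi_\lambda'(\lambda_j)\,\mathbf 1_{j=k}+\theta'(\lambda_j-\lambda_k),
\]
which is also the Jacobian of \eqref{eq:BE}.

\subsection{The Bethe roots}
Set
\begin{equation}\label{eq:vmu}
v=\frac{(\varepsilon')^\dr(q)}{2\pi\varrho(q)},\qquad \mu=-2\pi\sin\gamma\,\frac{\varrho(q)}{\cZ(q)},\qquad \mathfrak e(\rho)=\int_{-q}^q\varepsilon\varrho .
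\end{equation}
In Appendix~\ref{app:dress} we check that $\varrho$, $\cZ$, $v$ and $\Rea\tau$ are positive, and that
\begin{equation}\label{eq:ident}
\mathfrak e'(\rho)=\mu<0,\qquad \mathfrak e''(\rho)=\frac{\pi v}K,\qquad
\frac{\sin\gamma}{2\pi}\int_{-q}^q\varepsilon''\cZ=\frac{|\mu|vK}\pi .
\end{equation}

Let $I_j^0=j-\frac{N+1}2$. Let $z$ be the odd primitive of $2\pi\varrho$, computed at density $N/L$, and put $\lambda_j^0=z^{-1}(2\pi I_j^0/L)$. The following estimates are of the kind proved in \cite{Koz}. We allow \emph{real} values of the $I_j$, in order to interpolate between states.

\begin{lemma}\label{lem:roots}
Suppose that $|I_j-I_j^0|\leq C$ for all $j$ and that $|\phi|\le1$. For large $L$, the equations \eqref{eq:BE} have a unique solution in a fixed sup-norm neighborhood of $\lambda^0$. It depends smoothly on $(I,\phi,\gamma)$ and satisfies $\lambda_j=\lambda_j^0+O(1/L)$. Moreover $\xi_\lambda/L=z+O(1/L)$, together with all derivatives, and $G=G(\lambda)$ satisfies
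\begin{equation}\label{eq:Ginv}
(G^{-1})_{jk}=\frac{\mathbf 1_{j=k}}{\xi_\lambda'(\lambda_j)}+O(L^{-2}),\qquad
\sum_k(G^{-1})_{jk}\,\chi(\lambda_k)=\frac{\chi^\dr(\lambda_j)+o(1)}{\xi'_\lambda(\lambda_j)}
\end{equation}
for every continuous $\chi$. The first estimate also holds if one index is deleted from $G$.
\end{lemma}

\begin{proof}
We have $z(u)=p(u)-\int_{-q}^q\theta(u-\nu)\varrho(\nu)\,d\nu$. By Riemann sums, $\lambda^0$ therefore solves \eqref{eq:BE} up to $O(1)$.

Let $\lambda=\lambda^0+O(1/L)$, and write $G=D+\Theta$ with $D={\rm diag}(\xi'_\lambda(\lambda_j))$. The weights $2\pi/\xi_\lambda'(\lambda_j)$ are asymptotic to the spacings of the $\lambda^0_j$. Hence $1+\Theta D^{-1}$ is a Nystr\"om discretization of the invertible operator in \eqref{eq:dress}. Its inverse is thus bounded in sup norm, and it converges to the dressing on continuous functions \cite[Ch.~4]{Atk}. Deleting one node changes nothing in this argument. This gives the second estimate in \eqref{eq:Ginv}, and shows that $G^{-1}$ has norm $O(1/L)$ on $\ell^\infty$, hence on $\ell^1$ by symmetry. The first estimate follows from $G^{-1}=D^{-1}-D^{-1}\Theta G^{-1}$.

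The second derivative of the system \eqref{eq:BE} is $O(L)$ as a bilinear map on $\ell^\infty$. The Newton--Kantorovich theorem now gives the solution, uniformly for $\gamma$ in compact subsets of $(0,\pi)$.
\end{proof}

\subsection{The low-lying states}
Given two partitions $\alpha$ and $\alpha'$, of sizes $r$ and $r'$, take
\[
I_j=I_j^0+\alpha_{N+1-j}-\alpha'_j,\qquad\phi=0 .
\]
The corresponding Bethe vector is non-zero, because $\det G\neq0$. We call its normalization a \emph{Bethe state of level $(r,r')$}, and we denote by $\cB_{r,r'}$ the span of these states. We also introduce the local operator and the number
\[
y_x=\ii\Big[j_x,\sum_{|x'-x|\le1}(x'-x)\,n_{x'}\Big],\qquad Y=\langle y_x\rangle .
\]

\begin{thm}\label{thm:spec}
For large $L$, the Bethe states of bounded level are orthonormal, and the state of level $(0,0)$ is $\psi$ up to a phase. On a state of level $(r,r')$, the eigenvalues of $\cH$ and $T/\Lambda_0$ are
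\begin{equation}\label{eq:levels}
\frac{2\pi v}L\big(r+r'+o(1)\big)\qquad\text{and}\qquad\exp\Big(-\frac{2\pi}L\big(r\tau+r'\bar\tau+o(1)\big)\Big).
\end{equation}
Moreover,
\begin{equation}\label{eq:thermo}
E_{N+1}+E_{N-1}-2E_N\sim\frac{\pi v}{KL},\qquad \mu_L:=\frac{E_{N+1}-E_{N-1}}2\to\mu,\qquad |Y|\to\frac{|\mu|vK}\pi .
\end{equation}
\end{thm}

\begin{proof}
The real zeros of \eqref{eq:Teig} near $\pm q$ correspond to the unoccupied quantum numbers. Different Bethe states thus have different eigenvalues for some self-adjoint $T_0(u)$, and they are orthogonal.

At $\gamma=\pi/2$, the state with $I=I^0$ is the free-fermion ground state. Its energy is continuous in $\gamma$, and the lowest eigenvalue of $H$ is always simple. It therefore remains the ground state for all $\gamma$, as in \cite{YY}.

By \eqref{eq:Ginv}, every smooth function $\Phi$ satisfies
\begin{equation}\label{eq:additive}
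\frac{\partial}{\partial I_k}\sum_j\Phi(\lambda_j)=\frac{2\pi}L\,\frac{(\Phi')^\dr(\lambda_k)+o(1)}{2\pi\varrho(\lambda_k)} .
\end{equation}
Integrating from $I^0$ to $I$ with $\Phi=\varepsilon$ gives the first value in \eqref{eq:levels}. The second is obtained in the same way in Appendix~\ref{app:T}.

For a smooth $\Phi$, the midpoint rule gives
\[
\sum_j\Phi(\lambda^0_j)=L\int_{-q}^q\Phi\varrho+\frac{C_\Phi}L+o(1/L),
\]
where the integral is taken at density $N/L$ and $C_\Phi$ depends only on $\Phi$ and $\rho$. Apply this to $\theta(u-\cdot)$. For $I=I^0$, the defect of $\lambda^0$ in \eqref{eq:BE} is then $1/L$ times a fixed continuous function of $\lambda_j^0$, up to $o(1/L)$. By \eqref{eq:Ginv}, $\lambda_j-\lambda_j^0$ is $L^{-2}$ times another such function, up to $o(L^{-2})$. Consequently
\[
E_N=-\Delta L/2+L\,\mathfrak e(N/L)+\mathfrak e_1(\rho)/L+o(1/L),
\]
with the same constant $\mathfrak e_1(\rho)$ for $N-1$, $N$ and $N+1$. With \eqref{eq:ident}, this gives the first two statements in \eqref{eq:thermo}.

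Finally, spread the twist uniformly around the ring by a gauge transformation. The derivative of $Q$ at $\phi=0$ is then $\pm L^{-1}\sum_xy_x$. By the Hellmann--Feynman formula and \eqref{eq:HQeig},
\[
|Y|=\Big|\sin\gamma\sum_j\varepsilon''(\lambda_j)\,\partial_\phi\lambda_j\Big| .
\]
By \eqref{eq:Ginv} we have
\begin{equation}\label{eq:dphi}
\partial_\phi\lambda_j=\frac{\cZ(\lambda_j)+o(1)}{\xi'_\lambda(\lambda_j)} ,
\end{equation}
and the last identity of \eqref{eq:ident} completes the proof.
\end{proof}

\section{The 6V/XXZ correspondence: one-point functions}\label{sec:ff}

For a local operator $O_x$ and $k\in\frac{2\pi}L\Z$, we write $\hat O_k=\sum_xe^{\ii kx}O_x$. We set
\[
X_m=\hat n_{2\pi m/L},\qquad m\neq0 .
\]
This is a function of the row configuration, and multiplication by it raises the momentum by $2\pi m/L$. The next result is in substance contained in the form factor asymptotics of \cite{KKMST}. The case we need has a short direct proof.

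\begin{thm}\label{thm:ff}
Let $\beta,\beta'$ be Bethe states of bounded level. Suppose that the set of quantum numbers of $\beta'$ is obtained from that of $\beta$ by moving a single element by $m\ne0$. Then $|\langle\beta',X_m\beta\rangle|\to\sqrt K$.
\end{thm}

\subsection{From a marked line to a determinant}
Let $\lambda$ be the roots of $\beta$. Label the quantum numbers $I'$ of $\beta'$ so that $I'_k=I_k$ for $k\neq l$ and $I'_l=I_l+m$. Let $\nu(\phi)$ be the corresponding roots at twist $\phi$. A dot denotes the derivative at $\phi=0$.

The vector $|\nu(\phi)\rangle$ is an eigenvector of the translation composed with $e^{\ii\phi n_x}$. Pair this relation with $\langle\lambda|$, differentiate, and use $\langle\lambda|\nu(0)\rangle=0$. We find
\[
|\langle\lambda|n_x|\nu(0)\rangle|=\big|1-e^{2\pi\ii m/L}\big|\,\big|\partial_\phi\langle\lambda|\nu(\phi)\rangle\big|_{\phi=0} .
\]
The matrix element of $X_m$ is $L$ times that of $n_x$. So \eqref{eq:slavnov} gives
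\begin{equation}\label{eq:ffdet}
|\langle\beta',X_m\beta\rangle|=\big(2\pi|m|+o(1)\big)\,\Omega\,\frac{|\partial_\phi\det M|}{|\det G(\lambda)\det G(\nu)|^{1/2}},
\end{equation}
where everything is evaluated at $\phi=0$ and
\[
\Omega^2=\prod_{j,k}\frac{|\sinh(\lambda_j-\nu_k+\ii\gamma)|^2}{|\sinh(\lambda_j-\lambda_k+\ii\gamma)\sinh(\nu_j-\nu_k+\ii\gamma)|} .
\]

\subsection{Asymptotics of the determinant}
Interpolating in $I_l$ and using \eqref{eq:Ginv}, we obtain
\[
\nu_k-\lambda_k=O(L^{-2})\quad(k\neq l),\qquad \nu_l-\lambda_l\sim\frac{2\pi m}{\xi'_\lambda(\lambda_l)} .
\]
In particular $\sum_k|\nu_k-\lambda_k|=O(1/L)$. Since $\log\Omega$ is a sum of mixed second differences of a smooth function, $\Omega=1+O(L^{-2})$.

It also follows that $\xi_\lambda-\xi_\nu=O(1/L)$, together with its derivatives. Hence $\delta_k=O(1/L)$, and $|\nu_k-\lambda_j|\geq c_0|I_k'-I_j|/L$ whenever $I_k'\neq I_j$. By \eqref{eq:dphi}, $\dot\delta_k=\cZ(\nu_k)+o(1)$.

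We use twice the following bound. If $\|B\|_{\rm HS}\to0$ and ${\rm tr}\,B\to0$, then $\det(1+B)\to1$.

The entries of $G(\nu)-G(\lambda)$ are $O(1/L)$, except for the $(l,l)$ entry, which is $O(1)$. With \eqref{eq:Ginv}, this gives $\det G(\nu)\sim\det G(\lambda)$.

Let $M'$ and $G'$ be $M$ and $G(\lambda)$ with the index $l$ deleted. For $k\neq l$ we have $\delta_k=\xi_\lambda(\nu_k)-\xi_\lambda(\lambda_k)$. So \eqref{eq:M} gives
\[
(M'-G')_{kk}=O(1/L),\qquad (M'-G')_{jk}=O(1/|I_j-I_k|)\quad(j\neq k).
\]
The matrix $B=G'^{-1}(M'-G')$ thus has Hilbert--Schmidt norm $O(L^{-1/2})$ and trace $O(\log L/L)$. Therefore
\[
\det M'\sim\det G'=(G^{-1})_{ll}\det G\sim\frac{\det G(\lambda)}{\xi_\lambda'(\lambda_l)} .
\]
The absolute row and column sums of $M'-G'$ are $O(\log L)$. Hence $M'^{-1}$ and its transpose have norm $O(1/L)$ on $\ell^\infty$.

Write $\det M=S\det M'$, where $S=M_{ll}-M_{l\bullet}M'^{-1}M_{\bullet l}$ is the Schur complement. By orthogonality, $S=0$ at $\phi=0$. So $\partial_\phi\det M=\dot S\det M'$, with
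\[
\dot S=\dot M_{ll}-\dot M_{l\bullet}V-V'\dot M_{\bullet l}+V'\dot M'V,\qquad V=M'^{-1}M_{\bullet l},\quad V'=M_{l\bullet}M'^{-1}.
\]
The entries in row and column $l$ of $M$ are $O(1)$, so those of $V$ and $V'$ are $O(1/L)$. From \eqref{eq:M} we also have $\dot M_{jk}=O\big(L/(1+|I_k'-I_j|)\big)$. The last three terms of $\dot S$ are therefore $O(\log L)$, while
\[
\dot M_{ll}=\frac{\dot\delta_l}{\nu_l-\lambda_l}+O(1)\sim\frac{\cZ(q)\,\xi'_\lambda(\lambda_l)}{2\pi m}
\]
is of order $L$. Substituting in \eqref{eq:ffdet} gives the limit $\cZ(q)=\sqrt K$. This proves Theorem~\ref{thm:ff}.

\section{A lower bound on the spectral gap}\label{sec:gap}

The Bethe ansatz identifies the lowest state of each sector, but not the second one. We bound the latter by means of the Lee--Yang property of the chain, which goes back to \cite{SF}. We use the formalism of stable polynomials, as is done for the exclusion process in \cite{BBL}. Zero-freeness has been used elsewhere to bound spectral gaps, and we claim no novelty for that principle.

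\begin{thm}\label{thm:gap}
For $|\Delta|\le1$, the sequence $(E_N)$ is convex. The second eigenvalue $E_N'$ of $H$ in the sector with $N$ particles satisfies
\[
E_N'\geq\tfrac12(E_{N+1}+E_{N-1}).
\]
In particular, by \eqref{eq:thermo}, $\cH\geq c_0/L$ on the orthogonal complement of $\psi$ in that sector.
\end{thm}

\begin{proof}
A polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane. We use three standard facts \cite{BB,BH}.
\begin{itemize}
\item Up to the zero polynomial, stability is preserved by limits of bounded degree, by derivatives, and by setting variables to $0$.
\item A quadratic form with non-negative coefficients is stable if and only if its Hessian has exactly one positive eigenvalue.
\item To a matrix $A$ indexed by subsets of sites, attach the symbol $\sum A(\eta,\eta')\,x^\eta y^{(\eta')^c}$. If the symbol is stable, then $A$, acting on multi-affine polynomials in $x$, preserves stability, also in the presence of further variables.
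\end{itemize}

For small $\epsilon>0$, the two-site matrix $1-\epsilon e_1$ has symbol
\[
A_1(x_1x_2+y_1y_2)+A_2(x_1y_2+x_2y_1)+A_3(x_1y_1+x_2y_2),
\]
with $A_1=1+\epsilon\Delta/2$, $A_2=1-\epsilon\Delta/2$ and $A_3=\epsilon$. The eigenvalues of its Hessian are $A_1+A_2+A_3$ and the three numbers $2A_i-A_1-A_2-A_3$. The latter are non-positive, since $|\Delta|\leq1$. Apply these matrices successively to the stable polynomial $\prod_i(x_i+y_i)$. By Trotter's formula, $A=e^{-tH}$ has a stable symbol.

Fix two sites $i,j$ and a set $\zeta$ of $N-1$ other sites. Put $\eta=\zeta\cup\{i\}$ and $\eta'=\zeta\cup\{j\}$. By derivatives and specializations, extract the stable quadratic form in $x_i,x_j,y_i,y_j$ made of the terms in which both configurations agree with $\zeta$ outside $\{i,j\}$. The three products of coefficients of complementary monomials are
\[
P_1=A(\zeta,\zeta)\,A(\eta\cup\eta',\eta\cup\eta'),\qquad P_2=A(\eta,\eta)A(\eta',\eta'),\qquad P_3=A(\eta,\eta')^2 .
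\]
The Hessian has determinant $P_1^2+P_2^2+P_3^2-2(P_1P_2+P_1P_3+P_2P_3)$, and this must be non-positive. By Heron's formula, the numbers $\sqrt{P_1},\sqrt{P_2},\sqrt{P_3}$ satisfy the triangle inequalities.

Now fix $L$ and let $t\to\infty$. Then $P_1\asymp e^{-t(E_{N+1}+E_{N-1})}$ and $P_2\asymp P_3\asymp e^{-2tE_N}$. The inequality $\sqrt{P_1}\leq\sqrt{P_2}+\sqrt{P_3}$ gives convexity.

Next, let $\psi'$ be a real second eigenvector, and choose $\eta,\eta'$ on which $\psi'/\psi$ takes different values. The Cauchy--Binet formula bounds the Gram determinant $P_2-P_3$ from below by a positive multiple of $e^{-t(E_N+E_N')}$. On the other hand $P_2-P_3\leq\sqrt{P_1}\,(\sqrt{P_2}+\sqrt{P_3})$. Comparing the exponential rates gives the claim.
\end{proof}

\section{Saturation of the sum rule}\label{sec:sum}

From now on, all vectors lie in the sector with $N$ particles, and all local operators commute with the particle number. In this section we identify the vectors $X_m\psi$, and also the action of the energy current on $\psi$.

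\begin{thm}\label{thm:sat}
Fix $m\neq0$ and let $k=2\pi m/L$. The vector $X_m\psi$ is at distance $o(1)$ from $\cB_{m,0}$ if $m>0$, and from $\cB_{0,|m|}$ if $m<0$. Moreover $Y\to\mu vK/\pi$, and
\begin{equation}\label{eq:jpsi}
\big\|\hat j_k\psi-{\rm sgn}(m)\,v\mu\,X_m\psi\big\|\to0 .
\end{equation}
\end{thm}

Comparing a sum rule with a few explicit states is an idea of Feynman \cite{Fey}. The direct sum rule for $X_m$ is of no use here, because a finite fraction of it comes from high energies. We shall instead show that at low energy $n_x$ may be replaced by $e_x/\mu$, whose current is conserved.

\subsection{Absence of slow modes}
The next lemma says that spectral weight at energies of order $1/L$ forces spectral weight at all intermediate scales, and hence a logarithmic divergence. It is a finite-volume relative of the argument of Pitaevskii and Stringari \cite{PS}. Below, $|x|$ is the distance to $0$ in $\Z/L\Z$, and $k\in(-\pi,\pi]$.

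\begin{lemma}\label{lem:slow}
Let $\pi_k$ be positive measures on $(0,\infty)$, indexed by all momenta $k$ except possibly $k=0$. Suppose that
\begin{enumerate}
\item their total masses are at most $C$;
\item $\int\cos(\omega t)\,d\pi_k(\omega)=\sum_xe^{\ii kx}g_t(x)$, where $|g_t(x)|\leq Ce^{C|t|-|x|}$;
\item $L^{-1}\sum_k\int\omega^{-1}\,d\pi_k(\omega)\leq C$.
\end{enumerate}
Then, for every fixed $R$, we have $\pi_k((0,R/L])\to0$ uniformly in $|k|\leq R/L$.
\end{lemma}

\begin{proof}
Define $F_t(k)=\sum_xe^{\ii kx}g_t(x)$ for all $k$, including $0$. We first prove the Bernstein-type inequality
\begin{equation}\label{eq:bern}
|F_t(k)-F_t(k')|\leq C(1+t)|k-k'|\qquad\text{for } 0\leq t\leq\epsilon L,
\end{equation}
where $\epsilon$ is a small constant. Let $\ell=C_1(1+t)$, with $C_1$ so large that $\sum_{|x|>\ell}|x||g_t(x)|\leq C$. Let $\kappa$ be a smooth function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then $F_t$ is the sum of a bounded Lipschitz function and of the convolution $\sum_{k'}U(k-k')F_t(k')$, where
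\[
U(k)=\frac1L\sum_x\kappa(x/\ell)e^{\ii kx}.
\]
This kernel satisfies
\[
|U(0)|\leq C\ell/L,\qquad \sum_k|U(k)|\leq C,\qquad \sum_k|U(k+2\pi/L)-U(k)|\leq C\ell/L .
\]
By (1), $|F_t(k)|\leq C$ for $k\neq0$. The first two bounds on $U$ give $|F_t(0)|\leq C+\frac12|F_t(0)|$ when $\epsilon$ is small. So $F_t$ is bounded, and the third bound gives \eqref{eq:bern}.

Let $|k_0|\leq R/L$ and $\delta=\pi_{k_0}((0,R/L])$. The function $\varphi(x)=(2\sin(x/2)/x)^2$ is at least $1/2$ on $[0,1]$ and at most $2/x$ on $(0,\infty)$. Also, $\int\varphi(\omega t)\,d\pi_k(\omega)$ is an average of $F_{t'}(k)$ over $0\leq t'\leq t$.

Take a small constant $c_1$ and a large constant $R'\geq R$. For $R'/L\leq k\leq c_1\delta$, put $t=c_1\delta/k$. Then $1\leq t\leq\min(L/R,\epsilon L)$ and $|k-k_0|\leq 2k$. By \eqref{eq:bern},
\[
\int\frac{d\pi_k}{\omega}\geq\frac t2\int\varphi(\omega t)\,d\pi_k\geq\frac t2\Big(\frac\delta2-Ctk\Big)\geq\frac{c_1\delta^2}{8k}.
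\]
Summing over these $k$ and using (3), we get $\delta^2\log(c_1\delta L/R')\leq C$. Hence $\delta\to0$.
\end{proof}

Let $(\psi_i)$ be an orthonormal eigenbasis of $\cH$ in $\psi^\perp$, with eigenvalues $\omega_i>0$. Let $\Pi_R$ be the spectral projection of $\cH$ on $[0,R/L]$. To a bounded local Hermitian operator $O_x$ we attach the measures
\[
\pi_k^O=\frac1L\sum_i\omega_i\Big(|\langle\psi_i,\hat O_k\psi\rangle|^2+|\langle\psi_i,\hat O_{-k}\psi\rangle|^2\Big)\delta_{\omega_i}.
\]
With $O(t)=e^{\ii tH}Oe^{-\ii tH}$, their cosine transforms are
\begin{equation}\label{eq:cos}
\int\cos(\omega t)\,d\pi^O_k=\Rea\sum_xe^{\ii kx}\big\langle[O_0(t),[H,O_x]]\big\rangle .
\end{equation}
They therefore satisfy (1). They satisfy (2) by the Lieb--Robinson bound \cite{LR}.

If $\sum_xO_x$ commutes with $H$, the finitely many non-zero terms $\langle[O_0,[H,O_x]]\rangle$ add up to zero. The total mass of $\pi_k^O$, which is even in $k$, is then $\hat k^2$ times a trigonometric polynomial of bounded degree and bounded coefficients, where $\hat k=2\sin(k/2)$. In particular, for $k=2\pi m/L$,
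\begin{equation}\label{eq:fsum}
\langle\hat n_k\psi,\cH\hat n_k\psi\rangle\leq C/L,\qquad \langle\hat j_k\psi,\cH\hat j_k\psi\rangle\leq C/L .
\end{equation}
The second bound is where the conservation of the energy current enters.

\begin{lemma}\label{lem:lln}
Let $k=2\pi m/L$ with $m$ fixed.
\begin{enumerate}
\item[(a)] For every bounded local Hermitian operator $O_x$, we have $L^{-1}\|(\hat O_k-\langle\hat O_k\rangle)\psi\|\to0$.
\item[(b)] If $m\neq0$ and $R$ is fixed, then $\|\Pi_R(\hat e_k-\mu_L\hat n_k)\psi\|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Parseval's identity, the measures $\pi_k^O$ satisfy (3). Theorem~\ref{thm:gap} bounds the square of the quantity in (a) by
\[
\frac1L\int\frac{d\pi_k^O}\omega\leq C\,\pi_k^O((0,R/L])+\frac CR .
\]
Apply Lemma~\ref{lem:slow}, and then let $R\to\infty$.

(b) Put $\tilde e_x=e_x-\mu_Ln_x$. We first claim that
\begin{equation}\label{eq:varI}
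{\rm Var}_\psi\Big(\sum_{x\in J}\tilde e_x\Big)\leq C\qquad\text{for every interval }J .
\end{equation}
This is a simple case of the local energy bounds of \cite{AKL}. By the convexity in Theorem~\ref{thm:gap}, $\psi$ is a ground state of $\tilde H=\sum_x\tilde e_x$ among \emph{all} particle numbers. Write $\tilde H=A+A'+V+{\rm const}$. Here $A$ acts on $J$ and $A'$ on its complement, both have lowest eigenvalue $0$, and $V$ consists of the two connecting bonds. The lowest eigenvalue of $A+A'+V$ is at most $\|V\|$ in modulus, so $\|(A+A')\psi\|\leq2\|V\|$. As $A$ and $A'$ are commuting non-negative operators, $\|A\psi\|\leq2\|V\|$. This proves \eqref{eq:varI}.

We now apply Lemma~\ref{lem:slow} to $\pi_k=\hat k^{-2}\pi_k^{\tilde e}$, for $k\neq0$. Condition (1) holds because $\tilde H$ commutes with $H$. The same remark gives (2) at $t=0$. The density $\tilde e$ has a local current $\tilde\jmath$, and $\omega^2\pi_k=\pi_k^{\tilde\jmath}$. So the second time derivative of the cosine transform of $\pi_k$ is given by \eqref{eq:cos} with $O=\tilde\jmath$, up to a sign. Integrating twice gives (2) for all $t$.

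For $J$ of length $\ell$, the variance in \eqref{eq:varI} equals
\[
\frac1{L^2}\sum_{k\neq0}\frac{2-2\cos k\ell}{\hat k^2}\,\big\|(\hat e_k-\mu_L\hat n_k)\psi\big\|^2 .
\]
Averaging over $\ell=1,\dots,L$ gives (3).

Finally, Theorem~\ref{thm:gap} bounds the square of the norm in (b) by $CL^2\hat k^2\,\pi_k((0,R/L])$, which tends to $0$.
\end{proof}

\subsection{The mixed sum rule}
We now prove Theorem~\ref{thm:sat}. For $k,k'=O(1/L)$, direct computations give
\begin{equation}\label{eq:comm}
[H,\hat e_k]=-\ii(1-e^{-\ii k})\,\hat j_k,\qquad [\hat j_k,\hat n_{k'}]=k'\,\hat y_{k+k'}+O(1/L),
\end{equation}
where the error is in operator norm. Take $k=2\pi m/L$ and evaluate $\langle[[\hat e_{-k},H],\hat n_k]\rangle$ in two ways:
\begin{equation}\label{eq:mixed}
L\langle\hat e_k\psi,\cH\hat n_k\psi\rangle+L\langle\hat n_{-k}\psi,\cH\hat e_{-k}\psi\rangle=(2\pi m)^2\,Y+o(1).
\end{equation}

High energies contribute little to the left-hand side. Indeed, by \eqref{eq:comm} and \eqref{eq:fsum},
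\[
\langle\hat e_k\psi,\cH(1-\Pi_R)\hat e_k\psi\rangle\leq\frac{L^2}{R^2}\,\hat k^2\,\langle\hat j_k\psi,\cH\hat j_k\psi\rangle\leq\frac C{R^2L}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:fsum}, inserting $\Pi_R$ in \eqref{eq:mixed} costs $O(1/R)$. Once $\Pi_R$ is inserted, Lemma~\ref{lem:lln}(b) allows us to replace $\hat e_{\pm k}$ by $\mu\,\hat n_{\pm k}$. Hence
\begin{equation}\label{eq:low}
\sum_\pm L\,\langle X_{\pm m}\psi,\cH\Pi_RX_{\pm m}\psi\rangle=(2\pi m)^2\,\frac Y\mu+O(1/R)+o(1).
\end{equation}

Take $m>0$ and $R>2\pi vm$. There are $m$ Bethe states obtained from $I^0$ by moving one quantum number by $+m$, and they lie in $\cB_{m,0}$. There are also $m$ states for $-m$, which lie in $\cB_{0,m}$. By Theorems~\ref{thm:spec} and~\ref{thm:ff}, these $2m$ states contribute
\[
2m\cdot2\pi vm\cdot K+o(1)=(2\pi m)^2\,\frac{vK}\pi+o(1)
\]
to the left-hand side of \eqref{eq:low}. All other contributions are non-negative. But \eqref{eq:thermo} says that $|Y/\mu|\to vK/\pi$. We conclude that $Y\to\mu vK/\pi$, and that \emph{all other states together} contribute only $O(1/R)+o(1)$.

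Let $\epsilon_\pm$ be the component of $X_{\pm m}\psi$ orthogonal to these Bethe states. It is orthogonal to $\psi$, since its momentum is non-zero. By Theorem~\ref{thm:gap}, $\|\Pi_R\epsilon_\pm\|^2\leq C/R+o(1)$. By \eqref{eq:fsum}, $\|(1-\Pi_R)\epsilon_\pm\|^2\leq C/R$. Letting $R\to\infty$ gives $\|\epsilon_\pm\|\to0$.

It remains to prove \eqref{eq:jpsi}, for either sign of $m$. For large fixed $R$, \eqref{eq:comm}, Lemma~\ref{lem:lln}(b) and what we have just proved give
\[
\Pi_R\,\hat j_k\psi=k^{-1}\cH\,\Pi_R\,\hat e_k\psi+o(1)=\frac{v|k|}k\,\mu\,X_m\psi+o(1).
\]
By \eqref{eq:fsum}, $\|(1-\Pi_R)\hat j_k\psi\|^2\leq C/R$. This finishes the proof of Theorem~\ref{thm:sat}.

\section{The Gaussian limit}\label{sec:gauss}

\subsection{A single row}
We write $\E$ for expectations in the stationary chain, so that a row has law $\psi^2$.

\begin{thm}\label{thm:row}
The joint moments of $(X_m)_{m\geq1}$ converge to those of independent centered circular complex Gaussian variables with variances $Km$.
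\end{thm}

\begin{proof}
We first bound the moments. For a function $F$ of the row, $\langle F\psi,\cH F\psi\rangle$ is the sum of $\psi(\eta)\psi(\eta')|F(\eta)-F(\eta')|^2$ over the pairs $\{\eta,\eta'\}$ that differ by one nearest-neighbor jump. Using $2\psi(\eta)\psi(\eta')\leq\psi(\eta)^2+\psi(\eta')^2$ and Theorem~\ref{thm:gap}, we obtain
\begin{equation}\label{eq:poinc}
{\rm Var}\,F\leq CL\sum_x\E|\nabla_xF|^2 ,
\end{equation}
where $\nabla_x$ is the change caused by exchanging the sites $x$ and $x+1$. Let $F$ be real and centered, with $|\nabla_xF|\leq C/L$. Applying \eqref{eq:poinc} to the powers of $F$ gives
\[
\E F^{2r}\leq(\E F^r)^2+C\,\E(1+|F|)^{2r-2} .
\]
By induction, all moments of $F$ are bounded uniformly in $L$. This applies to the real and imaginary parts of $X_m$, and to $h_L(f,0)$.

Let now $F$ be a polynomial in finitely many of the $X_l$, $l\neq0$, and let $k=2\pi m/L$. We compute $\langle[\hat j_k,F]\rangle$ in two ways. Since $\hat j_k^*=\hat j_{-k}$, \eqref{eq:jpsi} gives
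\[
\langle[\hat j_k,F]\rangle=-2\,{\rm sgn}(m)\,v\mu\,\E[X_mF]+o(1).
\]
On the other hand, each $j_x$ changes each $X_l$ by $O(1/L)$. Taylor's formula and the moment bounds give
\[
\langle[\hat j_k,F]\rangle=\sum_l\big\langle\partial_lF\,[\hat j_k,X_l]\big\rangle+O(1/L)=-2\pi m\,Y\,\E[\partial_{-m}F]+o(1).
\]
In the last step we used \eqref{eq:comm} and Lemma~\ref{lem:lln}(a) with $O=y$. Since $Y\to\mu vK/\pi$, we obtain
\[
\E[X_mF]=K|m|\,\E[\partial_{-m}F]+o(1).
\]
This is the Gaussian integration by parts formula, and it determines all limiting moments.
\end{proof}

\subsection{From one row to the cylinder}
Consider the polynomials in the variables $X_m$, with the scalar product of the limiting Gaussian law. Let $\cF_{r,r'}$ be the span of the Wick monomials
\[
:\!\prod_{m\geq1}X_m^{d_m}X_{-m}^{d'_m}\!:\qquad\text{with}\quad\sum_mmd_m=r,\quad\sum_mmd_m'=r' .
\]
These spaces are mutually orthogonal, and $\dim\cF_{r,r'}=\dim\cB_{r,r'}$, since both count pairs of partitions. By Theorem~\ref{thm:row}, the map $F\mapsto F\psi$ is asymptotically isometric on each finite sum of them.

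\begin{thm}\label{thm:fock}
For every $F\in\cF_{r,r'}$, the distance from $F\psi$ to $\cB_{r,r'}$ tends to $0$.
\end{thm}

\begin{proof}
We use induction on $r+r'$. The case $r=r'=0$ is trivial. By symmetry between $X_m$ and $X_{-m}$, we may assume $r\geq1$.

Fix $1\leq m\leq r$. By the induction hypothesis and the equality of dimensions, there is an orthonormal basis $(F_\beta)$ of $\cF_{r-m,r'}$, depending on $L$ and indexed by the Bethe states $\beta$ of that level, such that $F_\beta\psi=\beta+o(1)$. We claim that every Bethe state $\beta'$ of level $(r,r')$ satisfies
\begin{equation}\label{eq:replace}
\langle\beta',X_mF_\beta\psi\rangle=\langle\beta',X_m\beta\rangle+o(1).
\end{equation}

Some care is needed, because $X_m$ is not uniformly bounded. Let $X$ be its real or imaginary part. Expanding each bond term gives
\[
0\leq e^{\mp\ii X}\cH e^{\pm\ii X}=\cH\pm\ii[\cH,X]+O(1/L).
\]
Thus $\pm\ii L[\cH,X]\leq L\cH+C$. With $\mathcal R=(1+L\cH)^{-1}$, it follows that $[\mathcal R,X_m]=-\mathcal R\,L[\cH,X_m]\,\mathcal R$ is bounded uniformly in $L$.

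Let $\sigma$ and $\sigma'$ be the eigenvalues of $\mathcal R$ on $\beta$ and $\beta'$. By \eqref{eq:levels}, $\sigma-\sigma'$ stays away from $0$. The operator $\psi^{-1}\mathcal R\psi$ is a Markov kernel with invariant law $\psi^2$, so it contracts every $L^p(\psi^2)$. The function $\psi^{-1}(\mathcal R-\sigma)F_\beta\psi$ therefore tends to $0$ in $L^2$ and is bounded in $L^8$. Its product with $X_m$ then tends to $0$ in $L^2$. Consequently
\begin{align*}
(\sigma'-\sigma)\langle\beta',X_m\beta\rangle&=\langle\beta',[\mathcal R,X_m]\beta\rangle=\langle\beta',[\mathcal R,X_m]F_\beta\psi\rangle+o(1)\\
&=(\sigma'-\sigma)\langle\beta',X_mF_\beta\psi\rangle+o(1),
\end{align*}
which proves \eqref{eq:replace}.

Let $A_m^*$ denote Wick multiplication by $X_m$. Its adjoint is $A_m=Km\,\partial_m$, so $\sum_{m\geq1}A_m^*A_m=Kr$ on $\cF_{r,r'}$. The difference $X_mF_\beta-A_m^*F_\beta$ lies in $\cF_{r-m,r'-m}$. By induction, it is asymptotically invisible to $\cB_{r,r'}$.

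Let $\Pi$ be the orthogonal projection on $\cB_{r,r'}$, and let $\mathcal T$ be the trace of the quadratic form $F\mapsto\|\Pi F\psi\|^2$ on $\cF_{r,r'}$. By \eqref{eq:replace},
\[
Kr\,\mathcal T=\sum_{m=1}^r\sum_\beta\|\Pi\,(A_m^*F_\beta)\psi\|^2=\sum_{m=1}^r\sum_{\beta,\beta'}|\langle\beta',X_m\beta\rangle|^2+o(1).
\]
Take a state $\beta'$ with partitions $(\alpha,\alpha')$. The ways of moving one of its quantum numbers down to a vacant position near the right edge are in bijection with the hooks of $\alpha$, and there are exactly $r$ hooks. Theorem~\ref{thm:ff} thus gives
\[
Kr\,\mathcal T\geq Kr\dim\cB_{r,r'}+o(1).
\]
The quadratic form is at most $(1+o(1))\|F\|^2$, and its trace is at least $\dim\cF_{r,r'}+o(1)$. It therefore converges to $\|F\|^2$, which is the claim.
\end{proof}

We can now prove Theorem~\ref{thm:main}. The kernel $P$ contracts every $L^p(\psi^2)$. By Theorem~\ref{thm:fock} and \eqref{eq:levels}, if $F\in\cF_{r,r'}$ and $t_L/L\to t\geq0$, then
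\begin{equation}\label{eq:mehler}
P^{t_L}F-e^{-2\pi t(r\tau+r'\bar\tau)}F\longrightarrow0
\end{equation}
in $L^2(\psi^2)$. As all moments are bounded, the convergence holds in every $L^p(\psi^2)$, $p<\infty$.

The limiting operator in \eqref{eq:mehler} is the transition semigroup of independent stationary complex Ornstein--Uhlenbeck processes with
\[
\E\big[X_m(t)\overline{X_m(0)}\big]=Km\,e^{-2\pi m\tau t},\qquad m\geq1,\ t\geq0 .
\]
By the Markov property and H\"older's inequality, all multi-time moments of the $X_m$ converge to those of these processes.

The $m$-th Fourier coefficient of $h$ is
\[
\frac1L\sum_xe^{2\pi\ii mx/L}h(x,\cdot)=\frac{X_m}{L(1-e^{2\pi\ii m/L})},
\]
which is asymptotic to $X_m/(-2\pi\ii m)$. By \eqref{eq:poinc}, its variance is bounded uniformly in $m$ and $L$. Since $f$ is smooth, the modes with large $|m|$ contribute uniformly little to $h_L(f,t)$ in $L^2$. The variables $h_L(f,t)$ also have bounded moments of all orders. They therefore converge in law and with all moments. The limiting covariance kernel is
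\[
\frac K{2\pi^2}\,\Rea\sum_{m\geq1}\frac1m\,e^{-2\pi m(\tau t+\ii(x-y))},
\]
which is \eqref{eq:cov}. Theorem~\ref{thm:main} is proved.

\section{Discussion/Conclusion}\label{sec:conclusion}

\subsection{The XXZ chain in a magnetic field}
The vector $\psi$ is the ground state of the XXZ ring at magnetization $\rho-1/2$. Theorem~\ref{thm:row} shows that its density modes are asymptotically Gaussian, with structure factor $K|k|/2\pi$ at $k=2\pi m/L$. Theorems~\ref{thm:spec} and~\ref{thm:gap} show that the gap in this sector is of exact order $1/L$. Theorem~\ref{thm:fock} identifies the Fock space of the density with the span of the particle--hole Bethe states. This is the bosonization of the density operator. It leaves open whether other low-lying states exist, but shows that polynomials in the density modes do not excite them.

\subsection{What is not covered}
Our theorem concerns a cylinder whose circumference is the macroscopic scale. We do not treat the limit in which $L\to\infty$ is taken first. The row averages of the height, which should form an independent Brownian motion, have been removed.

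We also impose no field on the horizontal arrows. For given weights, Theorem~\ref{thm:main} therefore covers a curve of slopes, parametrized by $\rho$. The other slopes correspond to a non-Hermitian chain, for which the positivity used in Section~\ref{sec:sum} is lost.

The restriction $\rho\neq1/2$ is essential to the method. At zero slope $\mu=0$, and the energy current no longer sees the density. For $\Delta<-1$ a Gaussian limit is still expected at non-zero slope, but the proof of Theorem~\ref{thm:gap} does not apply.

\appendix

\section{Dressed functions}\label{app:dress}

The facts below are essentially known \cite{YY,DGK}. We take from these references that $q\mapsto\int_{-q}^q\varrho$ is an increasing bijection from $(0,\infty)$ onto $(0,1/2)$.

Let
\[
\kappa_\alpha(\lambda)=\frac{\sin2\alpha}{\pi(\cosh2\lambda-\cos2\alpha)},\qquad\text{so that}\quad
\hat\kappa_\alpha(\omega)=\frac{\sinh((\pi/2-\alpha)\omega)}{\sinh(\pi\omega/2)} .
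\]
The kernel in \eqref{eq:dress} is $\kappa_\gamma$. Since $1+\hat\kappa_\gamma$ is bounded below by a positive constant, the equation is uniquely solvable.

\subsection*{Positivity}
Convolution with a non-negative even function that decreases on $\R_+$ preserves two cones: the non-negative functions, and the odd functions that are non-negative on $\R_+$. Let $\chi$ lie in one of these cones.

If $\gamma\geq\pi/2$, then $-\kappa_\gamma$ is such a kernel, of mass less than $1$. The Neumann series shows that $\chi^\dr-\chi$ lies in the same cone as $\chi$.

If $\gamma<\pi/2$, we rewrite \eqref{eq:dress} as
\begin{equation}\label{eq:outer}
\chi^\dr=\chi_\infty+\mathcal K*(\mathbf 1_{|\lambda|>q}\,\chi^\dr),\qquad \chi_\infty=\chi-\mathcal K*\chi,
\end{equation}
where
\[
\hat{\mathcal K}(\omega)=\frac{\sinh((\pi/2-\gamma)\omega)}{\sinh((\pi-\gamma)\omega/2)}\cdot\frac1{2\cosh(\gamma\omega/2)} .
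\]
Each factor is the Fourier transform of a positive even function that decreases on $\R_+$, and $\hat{\mathcal K}(0)<1/2$. So $\chi^\dr-\chi_\infty$ lies in the cone whenever $\chi_\infty$ does.

We apply this to four functions. The first two are positive, and the last two are odd and positive on $\R_+$:
\[
1,\qquad p',\qquad \varepsilon'=-\sin\gamma\,p'',\qquad \Rea\chi_w=-\pi\int_w^{\gamma-w}\kappa_\alpha'\,d\alpha .
\]
By Fourier transform, the corresponding functions $\chi_\infty$ are
\[
1-\hat{\mathcal K}(0),\qquad \frac{\pi/\gamma}{\cosh(\pi\lambda/\gamma)},\qquad
-\sin\gamma\,\partial_\lambda\frac{\pi/\gamma}{\cosh(\pi\lambda/\gamma)},\qquad
\Rea\frac{\pi/\gamma}{\sinh(\pi(\lambda+\ii w)/\gamma)} .
\]
These have the same positivity properties. Hence $\cZ$, $\varrho$, $v$ and $\Rea\tau$ are positive, and $\Rea\tau$ stays away from $0$ as $w\downarrow0$.

For $\gamma<\pi/2$ we also have
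\begin{equation}\label{eq:imag}
\varrho(\ii y)>0\qquad\text{for }|y|<\gamma/2 .
\end{equation}
Indeed, by \eqref{eq:outer}, $\varrho$ is a positive mixture of real translates of $1/\cosh(\pi\lambda/\gamma)$. Each of them has positive real part in the strip $|\Ima\lambda|<\gamma/2$, and $\varrho(\ii y)$ is real by symmetry.

\subsection*{Proof of \eqref{eq:ident}}
Differentiating \eqref{eq:dress} in $q$ gives, for even $\chi$,
\[
\frac d{dq}\int_{-q}^q\chi\varrho=2\varrho(q)\chi^\dr(q).
\]
Thus $d\rho/dq=2\varrho(q)\cZ(q)$ and $\mathfrak e'(\rho)=\varepsilon^\dr(q)/\cZ(q)=\mu$.

The function $\varepsilon^\dr-\mu\cZ$ vanishes at $\pm q$. Its derivative in $\lambda$ is therefore $\epsilon_1:=(\varepsilon')^\dr$, and its derivative in $q$ at fixed $\mu$ is zero. Hence $d\mu/dq=\epsilon_1(q)/\cZ(q)$, which gives $\mathfrak e''=\pi v/K$.

Finally, differentiate the equation for $\epsilon_1$ in $\lambda$ and integrate by parts:
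\[
\epsilon_1'+\kappa_\gamma*(\mathbf 1_{[-q,q]}\epsilon_1')=\varepsilon''+\epsilon_1(q)\big(\kappa_\gamma(\cdot-q)+\kappa_\gamma(\cdot+q)\big).
\]
Integrating against $\cZ$ over $[-q,q]$ gives
\[
\int_{-q}^q\varepsilon''\cZ=2\epsilon_1(q)-2\epsilon_1(q)\big(1-\cZ(q)\big)=2\epsilon_1(q)\cZ(q).
\]
By \eqref{eq:vmu}, this is the last identity of \eqref{eq:ident}.

\section{The eigenvalues of the transfer matrix}\label{app:T}

We prove the second formula in \eqref{eq:levels}. Let $\Lambda(u)$ and $\Lambda_0(u)$ be the values of \eqref{eq:Teig} for a Bethe state of level $(r,r')$ and for $\psi$.

\subsection*{The case $w>0$}
We first check that $e^{-\ii\xi_\lambda(-\ii w)}$ is exponentially small in $L$. Its modulus is
\[
(b/a)^L\prod_j\left|\frac{\sinh(\lambda_j+\ii w+\ii\gamma)}{\sinh(\lambda_j+\ii w-\ii\gamma)}\right| .
\]
If $\gamma\geq\pi/2$, each factor of the product is at most $1$, and $b<a$. If $\gamma<\pi/2$, the modulus equals $\exp\big(L\Ima z(-\ii w)+O(1)\big)$, and $\Ima z(-\ii w)$ has a negative limit by \eqref{eq:imag}.

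Up to an exponentially small error and a constant, $-\log\Lambda(-\ii w)$ is therefore $\sum_j\Phi(\lambda_j)$, with $\Phi'=\chi_w$. We have $\chi_w(-\lambda)=-\overline{\chi_w(\lambda)}$. Integrating \eqref{eq:additive} gives
\begin{equation}\label{eq:ratio}
L\log\frac{\Lambda(-\ii w)}{\Lambda_0(-\ii w)}\longrightarrow-2\pi(r\tau+r'\bar\tau).
\end{equation}

\subsection*{The case $w=0$}
Take a small disc around $u=0$, of radius independent of $L$ and less than $q/2$. In this disc $\xi_\lambda/L$ is univalent and real on the real axis. The zeros of the bracket in \eqref{eq:Teig} are then simple and are exactly the roots $\lambda_j$ in the disc, where they cancel the poles of the product. So $\Lambda$ and $\Lambda_0$ do not vanish there, and $D_L=L\log(\Lambda/\Lambda_0)$ is holomorphic.

Adjust the radius by $O(1/L)$, so that the boundary circle stays at distance at least $c_0/L$ from the roots. By \eqref{eq:Ginv}, the roots of the two states differ by $O(L^{-2})$, except for a bounded number of roots near $\pm q$, which differ by $O(1/L)$. Their functions $\xi$ differ by $O(1/L)$. For a suitable branch of the logarithm, \eqref{eq:Teig} then gives
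\[
|D_L(u)|\leq C\big(1+\big|\log|\Ima u|\big|\big)\qquad\text{on the circle.}
\]
This bound is integrable, so $D_L$ is locally bounded inside the disc. At the points $u=-\ii w$, with $w>0$ small, it converges by \eqref{eq:ratio}. By Vitali's theorem it converges at $u=0$, to the limit of the right-hand side of \eqref{eq:ratio} as $w\downarrow0$. This shows both that $\tau$ is well defined for $w=0$ and that \eqref{eq:levels} holds.

\end{document}
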